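\documentclass[10pt,a4paper]{article}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\w}{\omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\Leb}{\operatorname{Leb}}
\newcommand{\RR}{\mathcal R}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\numberwithin{equation}{section}

\title{\Large\textsc{Strange non-chaotic attractors and the Brjuno condition: on a question of Herman}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the frequencies for which the strange non-chaotic attractors of smooth quasiperiodically forced maps are necessarily filled in. If the frequency is not a Brjuno number, the closure of every such attractor of a $\mathcal C^1$-map has positive area, and hence box-counting dimension two. At a non-smooth saddle-node bifurcation, it contains almost every fibre of the region between attractor and repeller. For every Brjuno frequency, in contrast, we construct a non-uniformly hyperbolic $\mathcal C^\infty$-cocycle whose attractor and repeller together form a compact set, with at most two points in each fibre.
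\end{abstract}

\section{Introduction}

Quasiperiodic forcing can produce attractors with a complicated geometry in systems without any chaotic motion. The first examples go back to Million\v s\v cikov \cite{Mi}, Vinograd \cite{Vi} and Herman \cite{He}, and the phenomenon received its name from Grebogi, Ott, Pelikan and Yorke \cite{GOPY}. The natural setting is that of \emph{quasiperiodically forced (qpf) maps}
\begin{equation}\label{e.skew}
f\colon\T\times X\to\T\times X,\qquad(\theta,x)\mapsto(\theta+\w,f_\theta(x)),
\end{equation}
where $\T=\R/\Z$, the frequency $\w$ is irrational and $X$ is an interval or the circle.

An \emph{invariant graph} is a measurable function $\phi\colon\T\to X$ with relatively compact range such that $f_\theta(\phi(\theta))=\phi(\theta+\w)$ for almost every $\theta$. Graphs that agree almost everywhere are identified. The Lyapunov exponent of $\phi$ is $\lambda(\phi)=\int\log|f_\theta'(\phi(\theta))|\,d\theta$. We call $\phi$ a \emph{strange non-chaotic attractor} (SNA) if $\lambda(\phi)<0$ and $\phi$ has no continuous representative. The image of Lebesgue measure under $\theta\mapsto(\theta,\phi(\theta))$ is an ergodic measure. Its support $M(\phi)$, the \emph{essential closure} of $\phi$, is the set which a typical orbit on the attractor fills densely. It lies in the closure of the graph of every representative. The fibre of a set $M$ over $\theta$ is denoted by $M_\theta$.

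A basic route to SNA's is the collision of two invariant curves. Let $J$ be a compact interval and $\Gamma=\T\times J$. A \emph{saddle-node family} is a $\mathcal C^2$-family $(f_\beta)_{\beta\in[\beta_0,\beta_1]}$ of qpf maps with the following properties. On $\Gamma$ we have $f'_{\beta,\theta}>0$, $f''_{\beta,\theta}<0$ and $\partial_\beta f_{\beta,\theta}<0$. Both endpoints of $J$ satisfy $f_{\beta,\theta}(x)\le x$. Finally, $f_{\beta_0}$ has two continuous invariant graphs in $\Gamma$, whereas $f_{\beta_1}$ has no invariant graph there. Only the restrictions of the maps to $\Gamma$ matter.

\begin{thm}[{\cite[Theorem 6.1]{AJ}}]\label{t.AJ}
Every saddle-node family has a critical parameter $\beta_c$ such that $f_\beta$ has two continuous invariant graphs in $\Gamma$ for $\beta<\beta_c$ and no invariant graph in $\Gamma$ for $\beta>\beta_c$. The map $f_{\beta_c}$ has either one invariant graph in $\Gamma$, with zero exponent, or exactly two. In the second case they satisfy $\phi^-<\phi^+$ almost everywhere, and $\phi^+$ is an SNA.
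\end{thm}

In the second case the bifurcation is called \emph{non-smooth}. We then say that $\phi^+$ is \emph{filled in} if
\begin{equation}\label{e.filled}
M(\phi^+)_\theta=[\phi^-(\theta),\phi^+(\theta)]\quad\text{for almost every }\theta .
\end{equation}
The question whether an SNA fills the region between itself and the repeller goes back to Herman \cite{He}, whose examples are projective actions of non-uniformly hyperbolic $\mathrm{SL}(2,\R)$-cocycles. It is closely related to the conjecture of Ding, Grebogi and Ott \cite{DGO} that SNA's have box-counting dimension two.

Affirmative answers were given by Bjerkl\"ov for Schr\"odinger cocycles with large coupling \cite{Bj1} (see also \cite{Bj2}), by J\"ager for pinched skew products \cite{Ja}, and by Fuhrmann, Gr\"oger and J\"ager for an open set of saddle-node families \cite{FGJ}. These proofs require a Diophantine frequency, a large parameter and non-degenerate forcing. Dimension two has also been obtained for other special classes, see \cite{KKHO,MT}. On the negative side, \cite{Ja} contains non-invertible examples in which one representative of the SNA has isolated points. Such points do not belong to the essential closure. Minimal sets with disconnected fibres were constructed for forced circle homeomorphisms in \cite{BCJL}.

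We show that the general answer is decided by the arithmetic of $\w$, and that the Diophantine frequencies lie on the negative side. Let $q_n$ be the denominators of the convergents of $\w$. Recall that $\w$ is a \emph{Brjuno number} if
\[
\sum_n\frac{\log q_{n+1}}{q_n}<\infty .
\]
Brjuno numbers have full measure, and their complement is residual. Our first result needs no large parameter and no non-degeneracy, and its first part does not even need invertibility.

\begin{thm}\label{t.liouville}
Suppose $\w$ is not a Brjuno number. Let $\phi$ be an SNA of a $\mathcal C^1$-map of the form \eqref{e.skew}.
\begin{enumerate}[(i)]
\item For a set of $\theta$ of positive measure, $\phi(\theta)$ lies in a non-degenerate interval contained in $M(\phi)_\theta$. In particular, $M(\phi)$ has positive area and the graph of $\phi$ has box-counting dimension two.
\item If $\phi$ is the attractor of a non-smooth saddle-node bifurcation, then it is filled in.
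\item If $f$ is the projective action of an $\mathrm{SL}(2,\R)$-cocycle, then almost every fibre of $M(\phi)$ contains one of the two arcs joining the Oseledets directions.
\end{enumerate}
\end{thm}

For all remaining frequencies, taking the closure of the attractor may add nothing but the repeller.

\begin{thm}\label{t.brjuno}
Suppose $\w$ is a Brjuno number. Then there are $a,b\in\mathcal C^\infty(\T)$ with $a>0$ such that
\begin{equation}\label{e.moebius}
f(\theta,x)=\bigl(\theta+\w,\ b(\theta)-a(\theta)/x\bigr)
\end{equation}
has two graphs $1\le s\le u\le2$, invariant at every $\theta$, with the following properties.
\begin{enumerate}[(i)]
\item The union of the graphs of $s$ and $u$ is compact. In particular, $M(u)$ has at most two points in every fibre.
\item We have $s<u$ almost everywhere and $s=u$ on a residual set. Moreover, $\lambda(u)=-\lambda(s)<0$ and $u$ is an SNA.
\item The map $f$ is the critical map of a $\mathcal C^\infty$ saddle-node family with a non-smooth bifurcation, and $\phi^-=s$, $\phi^+=u$.
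\end{enumerate}
\end{thm}

\begin{cor}
For irrational $\w$ the following are equivalent.
\begin{enumerate}[(a)]
\item $\w$ is not a Brjuno number.
\item The attractor of every non-smooth saddle-node bifurcation over $\w$ is filled in.
\item The essential closure of every SNA of a $\mathcal C^1$-map over $\w$ has positive area.
\end{enumerate}
This remains true if (b) and (c) are restricted to $\mathcal C^\infty$-maps.
\end{cor}

\begin{rem}
The map \eqref{e.moebius} is the projective action of the $\mathrm{SL}(2,\R)$-cocycle $a^{-1/2}\left(\begin{smallmatrix}b&-a\\1&0\end{smallmatrix}\right)$, which is non-uniformly hyperbolic by (ii). The example thus belongs to Herman's linear setting. If $\w$ is Diophantine, Fourier series give a smooth solution of $g(\theta)+g(\theta+\w)=\log a(\theta)$. In the coordinate $e^{-g(\theta)}x$, the example then takes the Schr\"odinger form $x\mapsto V(\theta)-1/x$.
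\end{rem}

Theorem~\ref{t.liouville} leaves a null set of fibres uncontrolled, whereas the perturbative results in \cite{FGJ} describe every fibre. Theorem~\ref{t.brjuno} contradicts both versions of the filled-in property. It makes no assertion about real-analytic maps, and we do not determine the box-counting dimension of our examples.

The proof of Theorem~\ref{t.liouville} combines periodic approximation with Pliss times and a Kac-type estimate. The examples of Theorem~\ref{t.brjuno} are limits of uniformly hyperbolic systems, as in \cite{Mi,Vi}. The idea of perturbing a smooth cocycle where its stable and unstable directions are in flat contact is due to Wang and You \cite{WY}, building on Young \cite{Yo}. For the problem of continuity of the Lyapunov exponent, Liang, Tao and You \cite{LTY} observed that such constructions become harder for Liouvillean frequencies. The additional device that keeps the attractor from filling in is explained at the beginning of Section~\ref{s.brjuno}.

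\section{Preliminaries}

\subsection{Continued fractions and the Brjuno condition}

Let $\|\cdot\|$ be the distance to the nearest integer. We call the numbers $q_n$ \emph{denominators} and use the following standard facts. The signed errors $q_n\w-p_n$ alternate in sign and decrease in modulus, and $\|q_n\w\|<1/q_{n+1}$. If $Q$ is a denominator, then $\|k\w\|>1/(2Q)$ for $0<|k|<Q$. By the Denjoy--Koksma inequality, an interval $I$ contains at most $Q|I|+2$ out of any $Q$ consecutive points of an orbit of the rotation.

The Brjuno condition enters only through the next two lemmas.

\begin{lem}\label{l.kac}
Suppose $\w$ is not a Brjuno number. Let $P\subseteq\T$ have positive measure and put $\tau(\theta)=\min\{k\ge0\colon\theta+k\w\in P\}$. Let $c>0$ and $T_n=\lceil c\log q_{n+1}\rceil$. Then
\[
\liminf_{n\to\infty}\ q_n\Leb\{\tau=T_n\}=0 .
\]
\end{lem}

\begin{proof}
The rotation maps $\{\tau=t+1\}$ into $\{\tau=t\}$. Hence $F(t)=\Leb\{\tau=t\}$ is non-increasing, and $\sum_n(T_n-T_{n-1})F(T_n)\le\sum_tF(t)\le1$. If the lower limit were positive, $\sum_n(T_n-T_{n-1})/q_n$ would converge. The series $\sum_nT_{n-1}/q_n$ always converges, because $q_n$ grows at least exponentially. So $\sum_nT_n/q_n$ would converge, which is the Brjuno condition.
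\end{proof}

The following selection of denominators is a variant of one in \cite{AFK}.

\begin{lem}\label{l.scales}
Suppose $\w$ is a Brjuno number and $\kappa\ge2$. Then there are denominators $2\le Q_0<Q_1<\dots$ with $Q_{j+1}\ge Q_j^\kappa$ and $\sum_j(\log Q_{j+1})/Q_j<\infty$.
\end{lem}

\begin{proof}
Call a set of denominators $\ge2$ sparse if any two of its elements $q<q'$ satisfy $q'\ge q^\kappa$. The $q_n\geq2$ with $q_{n+1}\ge q_n^\kappa$ form a sparse set. Extend it to a maximal sparse set $\{Q_0<Q_1<\dots\}$, which is necessarily infinite.

Let $Q_j=q_n$ and let $q$ be the least denominator with $q\ge Q_j^\kappa$. By maximality, $Q_{j+1}\le q^\kappa$. If $q\ne q_{n+1}$, then the denominator $\tilde q$ preceding $q$ lies strictly between $Q_j$ and $Q_j^\kappa$. It does not belong to our set, so $q<\tilde q^{\,\kappa}<Q_j^{\kappa^2}$. In either case $\log Q_{j+1}\le\kappa^3\log q_{n+1}$.
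\end{proof}

\subsection{Separated sets}

A finite set $Z\subseteq\T$ is \emph{$(w,N)$-separated} if $\|x-x'-k\w\|>w$ for all $x,x'\in Z$ and $|k|<N$, except when $x=x'$ and $k=0$. The second part of the next lemma is a version of the marker lemma from symbolic dynamics.

\begin{lem}\label{l.sep}
Let $Q$ be a denominator.
\begin{enumerate}[(i)]
\item Let $Z$ be $(w,Q)$-separated, where $w\le1/(2Q)$. Then every interval of length greater than $4Qw\,\#Z$ contains a point $x\notin Z$ such that $Z\cup\{x\}$ is $(w,Q)$-separated.
\item Let $10^5\le H\le Q$ and $\eta\le1/(200Q)$, and let $Z$ be $(100\eta,Q)$-separated. Then there is a finite set $Y$, disjoint from $Z$, such that $Y\cup Z$ is $(20\eta,10^{-4}H)$-separated and every $\theta\in\T$ satisfies $\|\theta+k\w-y\|\le\eta$ for some $y\in Y$ and $|k|\le H/4$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) The excluded points form a set of measure at most $4Qw\,\#Z$.

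(ii) Let $Y_0$ be a maximal $(\eta,H/8)$-separated set. By maximality, it has the covering property with $|k|<H/8$. We replace its points one at a time by $y+t(y)\w$, with integers $0\le t(y)<H/8$. This preserves the covering property with $|k|\le H/4$.

Fix $y\in Y_0$ and consider the pairs $(y',m)$ with $y'\in Y_0\cup Z$, $|m|<H/4$ and $\|y-y'-m\w\|\le20\eta$. At most one of them has $y'\in Z$. Splitting the range of $m$ into four parts, we see that at most $4\cdot41$ have $y'\in Y_0$. A violation of the required separation between $y+t(y)\w$ and a point of $Z$, or a point already placed, comes from one of these pairs. Each pair excludes at most $2\cdot10^{-4}H+1$ values of $t(y)$, so an admissible value remains.
\end{proof}

\section{Non-Brjuno frequencies: filling in and box-counting dimension}

Under $q_n$ iterations, an orbit on $\phi$ drifts slowly along the base. If $M(\phi)$ has gaps just above and below most of its points, the drifting orbit is trapped between these gaps and keeps its rate of contraction. After $q_{n+1}$ iterations it has explored the whole circle, which forces $\phi$ to be continuous. Lemma~\ref{l.kac} ensures that the temporary losses of contraction are too short to disturb the drift.

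\begin{proof}[Proof of Theorem~\ref{t.liouville}]
(i) Write $M=M(\phi)$. We assume that $\{\phi(\theta)\}$ is a connected component of $M_\theta$ for almost every $\theta$, and show that $\phi$ has a continuous representative. If $X$ is an interval, we restrict the fibre maps to a compact interval containing the values of $\phi$ and extend them to $\R$. So we may assume that $X$ is $\R$ or $\T$ and that $f$ has bounded derivatives. We use the maximum metric on $\T\times X$.

\emph{Choice of constants.} Choose $\eta>0$ such that $\chi(\theta)=\log(|f'_\theta(\phi(\theta))|+\eta)$ has negative integral. Choose $L\ge1$ such that $\chi\le L$ and $|f_\theta'|,|\partial_\theta f_\theta|\le e^L$. Choose $\eps\in(0,1/12)$ such that
\begin{equation}\label{e.chi}
|f'_{\theta'}(x)|\le e^{\chi(\theta)}\quad\text{whenever }(\theta',x)\text{ is within }3\eps\text{ of }(\theta,\phi(\theta)).
\end{equation}
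For $0<\rho<\eps$, let $G$ be the set of $\theta$ for which there are points $x^-\in(\phi(\theta)-\eps,\phi(\theta))$ and $x^+\in(\phi(\theta),\phi(\theta)+\eps)$ with $d((\theta,x^\pm),M)>\rho$. By our assumption, $\Leb(G)\to1$ as $\rho\to0$. Let $\psi=\chi$ on $G$ and $\psi=L$ elsewhere, and fix $\rho$ and $\gamma>0$ with $\int\psi<-\gamma$.

For almost every $\theta$, the Birkhoff sums of $\psi+\gamma$ tend to $-\infty$ and hence attain a maximum. At that moment the orbit lies in
\[
P=\Bigl\{\theta\colon\sum_{k=0}^{m-1}\psi(\theta+k\w)\le-\gamma m\text{ for all }m\geq1\Bigr\},
\]
so $P$ has positive measure. Apply Lemma~\ref{l.kac} with $c=1/(2L+2\gamma)$. Take a large $n$ in a sequence realising the lower limit, and write $q=q_n$, $q'=q_{n+1}$, $T=T_n$ and $R=\|q\w\|$.

\emph{Choice of an orbit.} Translations are continuous in measure, and $q_n\w\to0$ in $\T$. So for large $n$ there is $\theta_0$ such that the points $\theta_k=\theta_0+k\w$ and $x_k=\phi(\theta_k)$ form an orbit in $M$ and
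\[
\theta_0,\theta_q\in P,\qquad d(x_q,x_0),\,d(x_{q'},x_0)\le\rho/2,\qquad\tau(\theta_k)\ne T\quad(0\le k<q).
\]
Since $\tau(\theta_q)=0$ and $\tau$ decreases only in unit steps, we have $\tau(\theta_k)<T$ for $0\le k\le q$. Let $\bar k\in\{0,\dots,q-1\}$ be the residue of $k$ modulo $q$, and put $\psi_k=\psi(\theta_{\bar k})$. Splitting sums at the first visit to $P$ and at the multiples of $q$, we obtain
\[
\sum_{k=0}^{m-1}\psi_k\le-\gamma m,\qquad\sum_{k=l}^{m-1}\psi_k\le(L+\gamma)T-\gamma(m-l)\qquad(0\le l\le m).
\]
Moreover, $Re^{(L+\gamma)T}=O(q'^{-1/2})$. Hence, for large $n$, every non-negative sequence $(\Delta_k)$ obeys the implication
\begin{equation}\label{e.gronwall}
\Delta_{k+1}\le e^{\psi_k}\Delta_k+e^LR\ \ (0\le k<m)\quad\Longrightarrow\quad\Delta_m\le e^{-\gamma m}\Delta_0+\rho/4 .
\end{equation}

\emph{The orbit is trapped.} We claim that for $0\le k\le q'$ we have $\Delta_k:=d(x_{k+q},x_k)\le\rho$ and
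\begin{equation}\label{e.trapped}
\theta_{\bar k}\in G\quad\Longrightarrow\quad d(x_k,x_{\bar k}),\,d(x_{k+q},x_{\bar k})\le\eps .
\end{equation}
Suppose $\Delta_0,\dots,\Delta_k\le\rho$. The points $(\theta_i,x_i)$ with $i=\bar k,\bar k+q,\dots,k+q$ lie in $M$, and their base points are within $(q'/q+1)R\le2/q\le\rho$ of $\theta_{\bar k}$. If $\theta_{\bar k}\in G$, their fibre coordinates therefore stay at distance greater than $\rho$ from the associated points $x^\pm$. As they move in steps of size at most $\rho$, they cannot leave $(x^-,x^+)$. This gives \eqref{e.trapped} for all indices up to $k$. By \eqref{e.chi}, the recursive inequality in \eqref{e.gronwall} holds for these indices; outside $G$ it holds by the choice of $L$. Thus $\Delta_{k+1}\le\rho$, and the claim follows.

\emph{A contracting box.} Let $I=[\theta_0-R,\theta_0+R]$ and $Y=[x_0-\eps,x_0+\eps]$. Write $f^k_\theta$ for the fibre maps of $f^k$. Given $(\theta,x)\in I\times Y$, now put $\Delta_k=d(f^k_\theta(x),x_k)$. As long as $\Delta_k\le2\eps$ and $k\le q'$, the estimates \eqref{e.chi} and \eqref{e.trapped} bound $|f'_{\theta+k\w}|$ by $e^{\psi_k}$ between $f_\theta^k(x)$ and $x_k$. By induction, \eqref{e.gronwall} yields
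\[
\Delta_k\le e^{-\gamma k}\eps+\rho/4,\qquad|(f_\theta^k)'(x)|\le e^{-\gamma k}\qquad(0\le k\le q').
\]
So for large $n$ and all $\theta\in I$, both $f_\theta^q$ and $f_\theta^{q'}$ map $Y$ into itself with Lipschitz constant $1/4$.

\emph{Continuity.} Let $\alpha,\alpha'$ be the signed errors of $q\w$ and $q'\w$. They have opposite signs and irrational ratio, and $|\alpha|+|\alpha'|<|I|$. On a half-open subinterval of $I$ of length $|\alpha|+|\alpha'|$, exactly one of the translations by $\alpha$ and $\alpha'$ keeps a given point inside. The resulting map is an irrational rotation. The set $\{\theta\in I\colon\phi(\theta)\in Y\}$ is almost everywhere forward invariant under all these rotations, and it has positive measure because $(\theta_0,x_0)\in M$. Hence it has full measure in $I$.

Choose a continuous $p\colon I\to[0,1]$ with $p(\theta)=0$ if $\theta-\alpha\notin I$ and $p(\theta)=1$ if $\theta-\alpha'\notin I$. The operator
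\[
(\mathcal Tv)(\theta)=p(\theta)\,f^q_{\theta-\alpha}(v(\theta-\alpha))+(1-p(\theta))\,f^{q'}_{\theta-\alpha'}(v(\theta-\alpha'))
\]
is a contraction of $L^\infty(I,Y)$. It preserves continuous functions and fixes $\phi|_I$. So $\phi$ agrees with a continuous function almost everywhere on $I$, and by invariance on each $I+k\w$ with $k\ge0$. The interiors of these intervals cover $\T$. Thus $\phi$ has a continuous representative, a contradiction.

By Fubini's theorem $M$ has positive area. The box-counting dimension of a set equals that of its closure, which completes the proof of (i).

(ii) The endpoints of the component of $M_\theta$ containing $\phi(\theta)$ define invariant graphs in $\Gamma$. They are distinct by (i), so they are $\phi^-$ and $\phi^+$ by Theorem~\ref{t.AJ}. The same reasoning applies to $\min M_\theta$ and $\max M_\theta$, and \eqref{e.filled} follows.

(iii) By (i) and ergodicity, the component of $\phi(\theta)$ is either the whole circle for almost every $\theta$, or a non-degenerate arc for almost every $\theta$. In the second case its endpoints are two distinct invariant graphs. The cocycle has positive exponent, so its only invariant graphs are the Oseledets directions.
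\end{proof}

\section{Brjuno frequencies: attractors with two-point fibres}\label{s.brjuno}

The example will be a limit of maps with two smooth invariant curves, which bound a decreasing sequence of strips. Where a strip is extremely narrow, a tiny vertical translation of the map has a large effect. It throws the upper curve close to the lower one, which it follows for a long time before climbing back. The lower curve does the same in backward time. We refer to the two places of return as the forward and backward \emph{feet}. If both lie in thin parts of the strip, then each new curve is everywhere close to one of the two old ones.

However, the translation has to be switched on continuously in $\theta$. The feet must therefore travel, and while they do, the new curves cross the strip. A crossing by the upper curve alone can be erased at the next stage, by pressing the strip onto its lower boundary. The same holds with the roles exchanged. The difficulty is that a single translation moves both feet at once. We use instead two translations, joined by a long thin part of the strip. Such a \emph{gate} can absorb an imbalance between the feet, so that they can be moved one at a time. Each stage of the construction first erases the crossings left by the previous one, and then joins many gates into a thinner one.

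\subsection{Strips and gates}

A \emph{strip} is a pair $\Sigma=(s,u)$ of $\mathcal C^\infty$-functions on $\T$ with $1\le s<u\le e^{1/10}$. We put $\delta=u-s$ and $\ell=\log(u/s)$, so that
\[
\ell\le\tfrac1{10},\qquad\ell\le\delta\le\tfrac98\ell .
\]
Let $|\Sigma|_\nu$ be the maximum of $2$ and the supremum norms of the derivatives of orders $1,\dots,\nu$ of $s$, $u$ and $\log\delta$. From
\begin{equation}\label{e.ell}
\ell=\delta\int_0^1\frac{dt}{s+t\delta}
\end{equation}
we get $|(\log\ell)'|\le2|\Sigma|_1$.

There is exactly one map $f^\Sigma$ of the form \eqref{e.moebius} for which $s$ and $u$ are invariant. Its coefficients are smooth, and
\begin{equation}\label{e.a}
a(\theta)=s(\theta)u(\theta)\,\delta(\theta+\w)/\delta(\theta)>0 .
\end{equation}
We use the relative height $y=(x-s)/\delta$ as a coordinate in the strip. A direct computation shows that
\begin{equation}\label{e.mult}
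f^\Sigma_\theta\text{ multiplies }\frac y{1-y}\text{ by }e^{\ell(\theta)} .
\end{equation}

Given $\theta$, write $\ell_k=\ell(\theta+k\w)$, and similarly $s_k,u_k,\delta_k$. Define $S_k=S_k(\theta)$ for $k\in\Z$ by $S_0=0$ and $S_{k+1}-S_k=\ell_k$. A \emph{stretch} is an interval $[k,k')$ of integers. Its \emph{length} is $k'-k$ and its \emph{mass} at $\theta$ is $S_{k'}-S_k$. It is \emph{$\eps$-thin} at $\theta$ if $\ell_i\le\eps$ for $k\le i<k'$. We say that $\Sigma$ has property $\RR(G,\eps,\rho)$ if, at every $\theta$, every stretch of mass at least $G$ contains an $\eps$-thin stretch of mass at least $\rho$.

From now on $\w$ is a Brjuno number. Take $(Q_j)$ from Lemma~\ref{l.scales}, for an absolute constant $\kappa$ specified in Section~\ref{s.induction}. Choose integers $D_j$ with
\begin{equation}\label{e.D}
D_j\ge\sqrt{Q_j},\qquad D_j/\log Q_{j+1}\to\infty,\qquad\sum_jD_j/Q_j<\infty .
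\end{equation}
After discarding finitely many terms and relabelling, we may assume that $1/Q_0$ and $\sum_jD_j/Q_j$ are smaller than any prescribed absolute constant. We use this without further comment. Put
\[
\eps_j=2^{-j},\qquad\sigma_j=Q_j^{1/4},\qquad H_j=\lfloor10^{-4}Q_j\rfloor,\qquad w_j=Q_j^{-10}.
\]
Thus $j+1\ll\sigma_j\ll D_j\ll H_j$. The letter $C$ denotes absolute constants.

\begin{defn}
A \emph{gate of level $j$} over an interval $I\subseteq\T$ is a pair of integers $A<B\le A+H_j$ with the following properties at every $\theta\in I$. The stretch $[A,B)$ is $\eps_j$-thin and has mass at least $\sigma_j$. If $j\ge1$, then $\ell_A,\ell_B\le e^{-D_j}$.
\end{defn}

\subsection{Narrowing a strip}

Suppose that $\Sigma$ has property $\RR(\sigma_j/100,\eps_{j-1},2j)$. If $[k,k')$ is an $\eps_{j-1}$-thin stretch of mass at least $2j$, then $v=(S_k+S_{k'})/2$ satisfies
\begin{equation}\label{e.centre}
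\ell_i\,e^{-|S_i-v|}\le2\eps_j\qquad\text{for all }i\in\Z .
\end{equation}
Hence, at each $\theta$, every real interval of length $\sigma_j/100+1$ contains a number $v$ satisfying \eqref{e.centre}. Given $N$, we call $v$ \emph{safe} at $\theta$ if $\ell_ie^{-|S_i-v|}\le20\eps_j$ for $|i|\le N$. These are the positions, measured in mass, at which a foot may rest.

\begin{defn}
A \emph{plan of level $j$} for such a strip consists of the following data.
\begin{enumerate}[(P1)]
\item An interval $I=[x-3w,x+3w]$ and an integer $N$ such that the sets $I+k\w$, $|k|\le N+1$, are disjoint. We call $[x-w,x+w]$ the \emph{core} and $\bigcup_{|k|\le N}(I+k\w)$ the \emph{tower}. Further, a bound $L\geq1$ for $|(\log\ell)'|$ on the tower.
\item Gates $(A_i,B_i)$, $1\le i\le n$, of level $j$ over $I$, and $NL$-Lipschitz functions $t_0,\dots,t_n$ on $I$. The functions $t_1,\dots,t_{n-1}$ are constant and safe at every point of $I$. On $I$ we require
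\[
|t_{i-1}+t_i-S_{A_i}-S_{B_i}|\le\sigma_j/10,
\]
and that the differences $t_0-S_{-N}$, $S_{A_i}-t_{i-1}$, $t_i-S_{B_i}$ and $S_N-t_n$ are all at least $H_j$.
\item A partition of $I$ into \emph{cells} of length $h\le(NL+N^2/w)^{-1}$. In the interior of each cell, two disjoint closed intervals of length $2w'$, called its \emph{forward} and \emph{backward window}.
\end{enumerate}
\end{defn}

The next proposition contains all the analysis needed for the construction. Its proof is given in the last section. A tilde marks quantities that belong to the new strip.

\begin{prop}\label{p.main}
For every plan of level $j$ there is a strip $\tilde\Sigma$ with $s\le\tilde s<\tilde u\le u$ which agrees with $\Sigma$ outside the tower and has the following properties.
\begin{enumerate}[(i)]
\item If $\theta\in I$ lies in no forward window, then $\tilde u_k$ is within $C\eps_j$ of $\{s_k,u_k\}$ for $|k|\le N$. If $\theta$ lies in no backward window, the same holds for $\tilde s_k$.
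\item If $\theta$ lies in the core, then
\[
\tilde u_k-s_k\le e^{S_k-t_n+\sigma_j}\ \ (B_n\le k\le N),\qquad u_k-\tilde s_k\le e^{t_0-S_k+\sigma_j}\ \ (-N\le k<A_1),
\]
and $\tilde\delta_{A_1}\le e^{t_0-S_{A_1}+\sigma_j}$. Moreover, for $\tilde\Sigma$ the stretch $[A_1,B_n)$ is $\eps_{j+1}$-thin and has mass at least $(n-1)\eps_{j+1}/100$.
\item At every $\theta\in I$, the times $|k|\le N$ split into at most $12$ stretches. Each of them is $\eps_j$-thin for $\tilde\Sigma$, or has mass at most $20$ for $\tilde\Sigma$, or satisfies $\tilde\ell_k\ge\ell_k/2$ throughout.
\item For $\nu\ge1$ let $\Theta=2^jN|\Sigma|_\nu/w'$. There is an integer $C_\nu\geq1$, depending only on $\nu$, with $|\tilde\Sigma|_\nu\le\Theta^{C_\nu}$. At points $\theta+k\w$ of the tower with $\theta$ in no window, the derivatives obey the same bound with $w$ in place of $w'$. Finally,
\[
f_\theta^{\tilde\Sigma}=e^{\alpha(\theta)}f_\theta^\Sigma+\zeta(\theta),
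\]
where $\|\alpha\|_{\mathcal C^\nu},\|\zeta\|_{\mathcal C^\nu}\le e^{-D_j}\Theta^{C_\nu}$ if $j\ge1$.
\end{enumerate}
\end{prop}

We will carry out finitely many plans at once, on towers that are far apart along orbits. Thin stretches then remain frequent.

\begin{lem}\label{l.thin}
Suppose $\Sigma$ also has property $\RR(G,\eps,\rho)$, where $\eps\ge\eps_j$ and $G\ge\max\{\rho,21\}$. Let $\tilde\Sigma$ result from plans of level $j$ such that, along every orbit, successive passages through towers are separated by stretches of mass at least $G$. Then $\tilde\Sigma$ has property $\RR(20G,\eps,\rho/2)$.
\end{lem}

\begin{proof}
Consider a stretch of new mass at least $20G$. If it meets two passages, it contains an unchanged stretch of mass at least $G$, and we are done. Otherwise, it splits into at most $14$ stretches of the three kinds in Proposition~\ref{p.main}(iii). One of these has new mass at least $G>20$. If it is thin, we are done. If not, then $\ell/2\le\tilde\ell\le\ell$ on it, and we apply $\RR(G,\eps,\rho)$.
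\end{proof}

\subsection{The inductive construction}\label{s.induction}

Put $K=25C_1^2$ and $\kappa=4C_1(K+12)$. We construct decreasing strips $\Sigma_j=(s^j,u^j)$, together with finite sets $Z_j$ whose points are labelled forward or backward. The points of $Z_j$ are the centres of the windows used in the passage from $\Sigma_{j-1}$ to $\Sigma_j$, and these windows have length $2w_j$. Let $U_j$ be the union of all towers used to obtain $\Sigma_j$ from $\Sigma_0$. The induction hypotheses are as follows.
\begin{enumerate}[(H1)]
\item For every interval $I$ of length $6w_j$, every stretch of length $H_j$ contains both times of a gate of level $j$ over $I$.
\item $\Sigma_j$ has property $\RR(10^{-4}\sigma_j,\eps_{j-1},4j)$.
\item $Z_j$ is $(10w_j,Q_j)$-separated and $\#Z_j\le Q_j^4$.
\item $|\Sigma_j|_1\le Q_j^K$.
\item $U_j$ is a union of at most $Q_j^3$ intervals. It contains at most $H_j/8$ out of any $Q_j$ consecutive points of an orbit.
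\end{enumerate}
They hold for the constant strip $\Sigma_0=(1,e^{1/10})$ with $Z_0=U_0=\emptyset$. Outside $U_j$ we have $\ell=1/10$. So by (H5), in a stretch of length at least $H_j$, at least three quarters of the times satisfy $\ell_k=1/10$.

Suppose that $\Sigma_j$ and $Z_j$ are given. We abbreviate $Q=Q_{j+1}$, $H=H_{j+1}$, $D=D_{j+1}$ and $\eta=Q^{-2}$.

\paragraph{Step 1: erasing the crossings.}
For each $x\in Z_j$ we make a plan with $w=w_j$, $N=100H_j$, $L=Q_j^{K+1}$ and $n=1$. Its core is the old window around $x$. By (H1), we can choose the gate $(A,B)$ in $[-2H_j,-H_j)$ if $x$ is a forward point, and in $(H_j,2H_j]$ if it is a backward point. Put
\[
t_0=\tfrac12(S_A+S_B)-2H_j,\qquad t_1=\tfrac12(S_A+S_B)+2H_j .
\]
Since $|S_A|,|S_B|\le H_j/5$ and $|S_{\pm N}|\ge5H_j$, the conditions in (P2) hold. The towers are disjoint by (H3).

We take $h=6Q_j^{-K-10}$ and $w'=w_{j+1}$. Altogether at most $Q_j^{K+10}$ windows are needed. By Lemma~\ref{l.sep}(i) and $Q\ge Q_j^\kappa$, their centres can be chosen in the middle halves of the cells so as to form a $(100\eta,Q)$-separated set $Z'$.

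Let $\Sigma_j^*=(s^*,u^*)$ be the resulting strip. Proposition~\ref{p.main}(ii) shows that on each set $[x-w_j,x+w_j]+k\w$ with $x\in Z_j$ and $|k|\le H_j$,
\begin{equation}\label{e.erase}
u^*-s^j\le\eps_j\ \text{ if $x$ is forward},\qquad u^j-s^*\le\eps_j\ \text{ if $x$ is backward}.
\end{equation}

If $|I|\le w_j$, then by (H3) the times $k$ at which $I+k\w$ meets one of the towers form blocks of length $2N+1\le Q_j/40$, whose centres are at least $Q_j$ apart. This gives the first three of the following properties of $\Sigma_j^*$.
\begin{enumerate}[(a)]
\item If $|I|\le w_j$, every stretch of length $Q_j$ contains a gate of level $j$ over $I$. Indeed, it contains an unchanged stretch of length $H_j$.
\item Every stretch of length $m\ge Q_j$ has mass at least $m/20$.
\item Property $\RR(\sigma_j/100,\eps_{j-1},2j)$ holds, by (H2) and Lemma~\ref{l.thin}.
\item Outside the sets $W+k\w$, where $W$ is a new window and $|k|\le100H_j$, we have $|(\log\ell)'|\le2Q_j^{C_1(K+12)}\le\sqrt Q$. This follows from (H4) and Proposition~\ref{p.main}(iv).
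\end{enumerate}

\paragraph{Step 2: building gates of the next level.}
We now work with $\Sigma_j^*$. Apply Lemma~\ref{l.sep}(ii) to $Z'$ to obtain a set $Y$. For each $x\in Y$ we make a plan of level $j$ with $w=2\eta$ and $N=1000D$. Note that $N\le10^{-5}H$. Hence the towers are disjoint, successive passages are at least $10^{-5}H$ apart, and the towers avoid the sets $W+k\w$ in (d). We may therefore take $L=\sqrt Q$. In particular, $S_k$ and $\log\ell_k$ vary by at most $1$ on $I$ for $|k|\le N$.

Let $n=\lceil100\sigma_{j+1}/\eps_{j+1}\rceil+1$. Put $e_1=e_n=2D$ and $e_i=Q_j$ for $1<i<n$. All $t_i$ will be constant, starting with $t_0=0$. Given $t_{i-1}$, consider the stretch of length $Q_j$ that begins at the first $k$ with $S_k(x)\ge t_{i-1}+e_i$. By (a), it contains a gate $(A_i,B_i)$ over $I$. By (c), we can choose $t_i$ which satisfies \eqref{e.centre} at $x$ and
\[
|t_i-(S_{A_i}(x)+S_{B_i}(x)-t_{i-1})|\le\sigma_j/100 .
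\]
As $2e^2<20$, the number $t_i$ is safe on all of $I$. We have $t_i-t_{i-1}\le2e_i+Q_j$ and $3nQ_j\le\sqrt Q\le D$, so that $t_n\le9D$. On the other hand, $|S_{\pm N}|\ge50D$ by (b). Hence all the gates lie in $[0,N]$. Moreover, on $I$,
\begin{equation}\label{e.depth}
S_{A_i}-t_{i-1}\ge e_i-\sigma_j,\qquad t_i-S_{B_i}\ge e_i-\sigma_j .
\end{equation}
Thus (P2) holds.

We take $h=12Q^{-4}$ and $w'=w_{j+1}$. At most $Q^4/6$ windows are needed. By Lemma~\ref{l.sep}(i), their centres can be chosen in the middle halves of the cells so that, together with $Z'$, they form a $(10w_{j+1},Q)$-separated set $Z_{j+1}$. Each centre is labelled by the type of its window. Let $\Sigma_{j+1}$ be the resulting strip.

\paragraph{Step 3: verification of the hypotheses.}
By Proposition~\ref{p.main}(ii), \eqref{e.depth} and the choice of $n$, the pair $(A_1,B_n)$ is a gate of level $j+1$ over the core $[x-2\eta,x+2\eta]$. Since $6w_{j+1}\le\eta$ and $N\le H/5$, the covering property of $Y$ gives (H1).

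By (a), $\Sigma_j^*$ has property $\RR(Q_j,\eps_j,\sigma_j)$. By (b), Lemma~\ref{l.thin} applies and gives $\RR(20Q_j,\eps_j,\sigma_j/2)$ for $\Sigma_{j+1}$. This implies (H2). Hypothesis (H3) holds by construction. Proposition~\ref{p.main}(iv) gives first $|\Sigma_j^*|_1\le Q^{13C_1}$ and then $|\Sigma_{j+1}|_1\le Q^{(13C_1+12)C_1}\le Q^K$, which is (H4).

The towers of Step 1 consist of at most $Q_j^5$ intervals, of total length at most $6Q_j^{-5}$. Those of Step 2 consist of at most $Q^2$ intervals. By the separation of $Y$, they have total length at most $CD/Q$ and contain at most $CD$ out of any $Q$ consecutive points of an orbit. Summing over all stages so far, we get
\begin{equation}\label{e.U}
\Leb(U_{j+1})\le\sum_i\bigl(6Q_i^{-5}+CD_{i+1}/Q_{i+1}\bigr)\le10^{-6}.
\end{equation}
Apply the Denjoy--Koksma inequality to $U_j$ and to the towers of Step 1. It shows that at most
\[
10^{-6}Q+2(Q_j^3+Q_j^5)+CD\le H/8
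\]
out of $Q$ consecutive points lie in $U_{j+1}$. This proves (H5) and completes the induction.

\subsection{Passage to the limit}

\begin{proof}[Proof of Theorem~\ref{t.brjuno}]
Fix $\nu$. By Proposition~\ref{p.main}(iv), there is $C'_\nu\geq1$ with
\[
\log|\Sigma_j^*|_\nu,\ \log|\Sigma_{j+1}|_\nu\le C_\nu'\bigl(\log|\Sigma_j|_\nu+\log Q_{j+1}\bigr).
\]
Hence $\log|\Sigma_j|_\nu\le(2C'_\nu)^j\log Q_j$. This is $o(\sqrt{Q_j})$, because $Q_j$ grows at least doubly exponentially. By \eqref{e.D}, we get $\log\Theta=o(D_j)$ for all plans of level $j$. So for large $j$ the corrections $\alpha$ and $\zeta$ of both steps have $\mathcal C^\nu$-norm at most $e^{-D_j/2}$. Each step adds $\alpha$ to $\log a$ and $\zeta e^{-\alpha}/a$ to $b/a$. The coefficients of $f^{\Sigma_j}$ therefore converge in $\mathcal C^\infty$ to functions $a>0$ and $b$. Let $f$ be the corresponding map \eqref{e.moebius}.

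The monotone limits $s=\lim s^j$ and $u=\lim u^j$ are invariant under $f$ at every point. The region $\Lambda$ between them is compact, being the intersection of the strips. From now on $\delta$ and $\ell$ refer to $s$ and $u$.

(i) Fix a point of the base and consider one of the two steps of level $j$. By Proposition~\ref{p.main}(i), both new endpoints of the fibre are within $C\eps_j$ of the set of old endpoints, unless the point lies in $W+k\w$ for a window $W$ of this step and some $|k|\le N\le H_{j+1}$.

Suppose this happens for a forward window. Then the new lower endpoint is still within $C\eps_j$ of an old endpoint. It equals $s^{j+1}$, since Step 2 does not touch the sets $W+k\w$ from Step 1. By \eqref{e.erase} at level $j+1$, the whole fibre of $\Lambda$ is within $\eps_{j+1}$ of it. Backward windows are symmetric.

Add up these errors from level $j$ on, stopping at the first exceptional step if there is one. We find that the graphs of $s$ and $u$ lie in the closed set
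\[
\bigl\{(\theta,x)\colon d\bigl(x,\{s^j(\theta),u^j(\theta)\}\bigr)\le C\eps_j\bigr\}
\]
for every $j$. So every fibre of the closure of their union is covered by two arbitrarily short intervals, and has at most two points. Such a fibre contains $s(\theta)$ and $u(\theta)$ and lies between them. It therefore equals $\{s(\theta),u(\theta)\}$.

(ii) The set $\{\delta>0\}$ is invariant and has positive measure by \eqref{e.U}, so it has full measure. By (H1), $\inf\delta=0$. Since $\delta(\theta+\w)\le\|a\|_\infty\delta(\theta)$, each of the open sets $\{\delta<\eps\}$ contains arbitrarily long orbit segments and is therefore dense. Hence $\{\delta=0\}$ is residual.

By \eqref{e.a}, the bounded function $\log(a/(su))$ is a measurable coboundary, so its integral vanishes. As $f_\theta'(x)=a(\theta)/x^2$, we obtain $\lambda(s)=-\lambda(u)=\int\ell>0$.

If $u$ had a continuous representative, then by unique ergodicity of the rotation this curve would attract a uniform neighbourhood of itself. That neighbourhood would contain $(\theta,s(\theta))$ for a set of $\theta$ of positive measure. We would get $\delta(\theta+k\w)\to0$ almost everywhere on this set, contradicting recurrence. So $u$ is an SNA.

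(iii) By \eqref{e.mult} and recurrence, $f$ has no invariant graphs other than $s$ and $u$. Let $J=[1/\gamma,\gamma]$, where $\gamma>2$ is so large that $f_\theta(x)<x$ at both endpoints. Put $f_{\beta,\theta}(x)=f_\theta(x)-\beta x$. For $\beta$ in a small interval around $0$, the inequalities required of a saddle-node family hold.

Let $\beta>0$ and suppose that $f_\beta$ has an invariant graph $\psi$ in $\Gamma$. Then $f$ maps $\psi$ above $\psi+\beta/\gamma$. By monotonicity, every point between $\psi$ and $\psi+\beta/\gamma$ has a full $f$-orbit in $\Gamma$. The bounding graphs of the set of such orbits are invariant, so $\delta\ge\beta/\gamma$ almost everywhere. This is impossible, since $\{\delta<\beta/\gamma\}$ is open and non-empty.

Let $\beta<0$. For large $j$, the curve $g=u^j$ is mapped strictly above itself by $f_\beta$, so the band $g\le x\le\gamma$ is mapped into its interior. For two full orbits $x_k\le x_k'$ in this band, concavity shows that the bounded quantity $(x'_k-x_k)/(x_k-g(\theta+k\w))$ is contracted by a uniform factor at each step. It must therefore vanish. The maximal invariant subset of the band is thus a compact graph, that is, a continuous curve. The same argument for $f_\beta^{-1}$, after reflection of the fibres, gives a second curve below $g$.

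Hence $(f_\beta)$ is a saddle-node family with $\beta_c=0$, and the bifurcation is non-smooth by (ii).
\end{proof}

\section{Proof of Proposition~\ref{p.main}}

We write $\sigma=\sigma_j$, $H=H_j$, $\eps=\eps_{j+1}$, $g=\sigma/100$ and $c_i=(S_{A_i}+S_{B_i})/2$. Every gate has mass between $\sigma$ and $H/10$. We first choose the feet, then define the new strip by explicit formulas, and finally check the four assertions.

\paragraph{The feet.}
Let $w_0'=w/(2n+1)$. For $1\le i\le n$, let $\chi_i(\theta)$ be the piecewise affine function of $|\theta-x|$ which equals $1$ up to $2w-2iw_0'$, equals $0$ from $2w-(2i-1)w_0'$ on, and is affine in between. The cells are shorter than $w_0'$. So for each cell there is an index $i$ with
\begin{equation}\label{e.oneatatime}
\chi_1=\dots=\chi_{i-1}=1,\qquad\chi_{i+1}=\dots=\chi_n=0\qquad\text{on the cell}.
\end{equation}
On cells that meet the core, all $\chi_i$ equal $1$. Put
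\[
\hat v_i^+=c_i+\chi_i\,(t_i-c_i),\qquad\hat v_i^-=c_i+\chi_i\,(t_{i-1}-c_i).
\]
Since $n\le N$ and $S_N-S_{-N}\le N/5$, these functions are $(NL+N^2/w)$-Lipschitz. By (P3), they vary by at most $1$ on each cell. The same is true of $S_k$ and $\log\ell_k$ for $|k|\le N$.

At each endpoint of a cell, let $v_i^+$ be the largest safe number $\le\hat v_i^+$, and let $v_i^-$ be the smallest safe number $\ge\hat v_i^-$. Extend $v_i^+$ to $I$ so that it is locally constant outside the forward windows. Inside these, interpolate with a rescaled copy of a fixed monotone smooth step function. Extend $v_i^-$ in the same way, using the backward windows. Then on $I$ we have
\begin{equation}\label{e.feet}
|v_i^\pm-\hat v_i^\pm|\le2g,\qquad|v_i^++v_i^--2c_i|\le\sigma/5,\qquad v_i^+\le t_i\le v_{i+1}^-\ \ (1\le i<n).
\end{equation}
The constants $t_1,\dots,t_{n-1}$ are safe. Hence $v_i^+=t_i=v_{i+1}^-$ on every cell on which $\chi_i=\chi_{i+1}=1$.

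\paragraph{The new strip between the gates.}
Let $\chi\colon I\to[0,1]$ be a rescaled copy of a fixed smooth bump function which equals $1$ on $[x-2w,x+2w]$ and vanishes near $\partial I$. For $\theta\in I$ and $|k|\le N$, we define the relative heights $y_k^-<y_k^+$ of $\tilde s_k$ and $\tilde u_k$. We write $d_k=y_k^+-y_k^-$, so that $\tilde\delta_k=d_k\delta_k$.

Put $B_0=-N$ and $A_{n+1}=N+1$, and call $[B_i,A_{i+1})$ the \emph{$i$-th segment}, for $0\le i\le n$. On it, let
\[
p_k=\chi\,e^{v_i^+-S_k},\qquad r_k=\chi\,e^{S_k-v_{i+1}^--\eps},
\]
with the conventions $p_k=0$ if $i=0$ and $r_k=0$ if $i=n$. Define
\begin{equation}\label{e.segment}
y_k^+=\frac1{1+p_k},\qquad y_k^-=\frac{r_k}{1+r_k},\qquad\text{so that}\qquad d_k=\frac{1-p_kr_k}{(1+p_k)(1+r_k)} .
\end{equation}
By \eqref{e.feet}, $1-p_kr_k\ge1-e^{-\eps}\ge\eps/2$. By \eqref{e.mult}, both $y^+_k$ and $y_k^-$ are orbits of $f^\Sigma$ along the segment. We use the formulas for $p_k$, $r_k$ and $d_k$ also at $k=A_{i+1}$. Note that
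\begin{equation}\label{e.small}
\chi_i=0\ \Longrightarrow\ p_k\le e^{-\sigma/4}\ \ (B_i\le k\le A_{i+1})\quad\text{and}\quad r_k\le e^{-\sigma/4}\ \ (B_{i-1}\le k\le A_i).
\end{equation}
These bounds hold even without the factor $\chi$. Where $\chi<1$, all $\chi_i$ vanish.

\paragraph{The new strip inside a gate.}
Fix a gate $(A,B)=(A_i,B_i)$ with mass $m=S_B-S_A$. We look for two orbits in the strip whose relative distance is $d_A$ at time $A$ and $d_B$ at time $B$.

We have $r_B\le p_B$. This is trivial for $i=n$, and for $i<n$ it follows from
\[
v_i^++v_{i+1}^-\ge c_i-2g+t_i\ge2S_B .
\]
In particular $r_B<1$. Since $1/d_k-1=(p_k+r_k+2p_kr_k)/(1-p_kr_k)$, we get $p_B\le1/d_B-1\le8p_B/\eps$. Symmetrically, $p_A\le r_A$ and $r_A\le1/d_A-1\le8r_A/\eps$. Furthermore, $p_B=r_A\,e^{v_i^++v_i^--2c_i+\eps}$. By \eqref{e.feet} and $\sigma/5+\eps+\log(8/\eps)\le\sigma\le m$, it follows that
\begin{equation}\label{e.balance}
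1/d_A-1\le e^m(1/d_B-1),\qquad1/d_B-1\le e^m(1/d_A-1).
\end{equation}

By \eqref{e.mult}, a stretch of mass $t$ acts on relative heights by $y\mapsto e^ty/(1+(e^t-1)y)$. Put $\tau=e^m-1$ and $Y^\pm=1+\tau y_A^\pm$. Our two requirements then read
\[
Y^+-Y^-=\tau d_A,\qquad Y^+Y^-=e^md_A/d_B .
\]
Their positive solution is
\begin{equation}\label{e.Y}
Y^+=\tfrac12\Bigl(\tau d_A+\sqrt{\tau^2d_A^2+4e^md_A/d_B}\Bigr),\qquad Y^-=\frac{e^md_A}{d_BY^+}.
\end{equation}
For a fixed difference, the product $Y^+Y^-$ increases with $Y^-$. Hence $1\le Y^-$ and $Y^+\le e^m$ hold if and only if
\[
1+\tau d_A\le e^md_A/d_B\le e^m(e^m-\tau d_A).
\]
This is exactly \eqref{e.balance}. So $0\le y_A^-<y_A^+\le1$, and we let $y_k^\pm$, for $A\le k<B$, be the orbits of these two points. With $t=S_k-S_A$, they are given by
\begin{equation}\label{e.bridge}
y_k^\pm=\frac{e^t(Y^\pm-1)}{E^\pm},\qquad d_k=\frac{e^t\tau^2d_A}{E^+E^-},\qquad E^\pm=(e^m-e^t)+(e^t-1)Y^\pm\ge\tau .
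\end{equation}
Since $E^\pm=(e^m-Y^\pm)+e^t(Y^\pm-1)$, the quantity $1/d_k$ is a combination of $e^t$, $1$ and $e^{-t}$ with non-negative coefficients. Therefore
\begin{equation}\label{e.convex}
\min\{d_A,d_B\}\le d_k\le e^md_B\qquad(A\le k<B).
\end{equation}

This completes the definition of $\tilde\Sigma$ on the tower. Where $\chi=0$, all formulas give $y_k^-=0$ and $y_k^+=1$. So $\tilde\Sigma$ is a smooth strip contained in $\Sigma$.

\paragraph{Proof of (i).}
Inside a gate we have $\delta_k\le2\eps_j$, and there is nothing to prove. On the $0$-th segment, $\tilde u_k=u_k$. On the $i$-th segment with $i\ge1$, the distance from $\tilde u_k$ to $\{s_k,u_k\}$ is at most
\[
\delta_k\min\{p_k,1/p_k\}\le\delta_ke^{-|S_k-v_i^+|}.
\]
Here we used that $v_i^+\le S_k$ where $\chi<1$. If $\theta$ lies in no forward window, then $v_i^+(\theta)$ is safe at an endpoint of the cell of $\theta$. As $S_k$ and $\log\ell_k$ vary by at most $1$ on the cell, the last expression is at most $C\eps_j$. The argument for $\tilde s_k$ is symmetric.

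\paragraph{Proof of (ii).}
On the core, $\chi=1$, $v_n^+\ge t_n-2g$ and $v_1^-\le t_0+2g$. The three inequalities follow from $y_k^+\le1/p_k$ on the last segment, from $1-y_k^-\le1/r_k$ on the $0$-th one, and from $d_{A_1}\le1/r_{A_1}$.

On the $i$-th segment with $1\le i<n$ we have $p_kr_k=e^{-\eps}$, so $d_k\le\eps$. Inside a gate, \eqref{e.convex} gives $d_k\le e^{H/10}/p_B\le e^{-H/2}\le\eps$. As $\tilde\ell_k\le d_k$, the stretch $[A_1,B_n)$ is $\eps$-thin for $\tilde\Sigma$.

For $1\le i<n$, the times with $|S_k-t_i|\le1$ lie in the $i$-th segment and have old mass at least $1$. At these times $p_k,r_k\le e$, so $d_k\ge\eps/28$. Since $\tilde\ell_k\ge\frac89d_k\ell_k$, each of these $n-1$ segments has new mass at least $\eps/100$.

\paragraph{Proof of (iii).}
Along a segment, $p_k$ decreases and $r_k$ increases. Any segment therefore splits into three stretches, possibly empty: an initial one on which $p_k>1/10$, a middle one on which $p_k,r_k\le1/10$, and a final one on which $r_k>1/10$. On the middle one, $d_k\ge4/5$ and hence $\tilde\ell_k\ge\ell_k/2$. On the initial one,
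\[
\tilde\ell_k\le\tfrac98\,\ell_k/p_k\le\tfrac98\,(1/p_{k+1}-1/p_k),
\]
so its new mass is at most $20$. The final one is treated in the same way, using $\ell_k/r_k\le e^{1/10}(1/r_k-1/r_{k+1})$.

Now let $i$ be as in \eqref{e.oneatatime}. The segments with numbers $0$, $i-1$ and $i$ contribute at most nine stretches. The stretch $[A_i,B_i)$ is $\eps_j$-thin. If $i>1$, so is $[A_1,B_{i-1})$, because it consists of gates and of segments with $p_kr_k=e^{-\eps}$. If $i<n$, there remains $[A_{i+1},N+1)$. There we have $d_k\ge4/5$, by \eqref{e.small}, the inequality $p_{A_{i+1}}\le r_{A_{i+1}}$ and \eqref{e.convex}. This gives at most twelve stretches.

\paragraph{Proof of (iv).}
Fix $\nu$. Call a function of $\theta\in I$ \emph{tame} if its derivatives of orders $1,\dots,\nu$ are bounded by a power of $\Theta$ whose exponent depends only on $\nu$. Call a positive function $F$ \emph{log-tame} if $\log F$ is tame. Equivalently, the quotients $F^{(l)}/F$ with $l\le\nu$ are bounded by such a power.

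Arbitrary finite sums of uniformly log-tame functions are log-tame. So are products, quotients and square roots of log-tame functions, and we use only a bounded number of these operations. Bounded log-tame functions are tame, and tame functions $F\ge1/\Theta$ are log-tame.

The functions $\delta_k$ and $\ell_k$ are log-tame by \eqref{e.ell}. The functions $S_k$, $v_i^\pm$ and $\chi$ are tame. On $[x-2w,x+2w]$, the functions $p_k$ and $r_k$ are log-tame or zero. On the rest of $I$ they are bounded and tame, by \eqref{e.small}. In both cases $1+p_k$ and $1+r_k$ are log-tame. The function $1-p_kr_k$ is tame and at least $\eps/2\geq1/\Theta$. So in \eqref{e.segment} the $y_k^\pm$ are tame and $d_k$ is log-tame.

The mass $t$ of a non-empty stretch is both tame and log-tame. The function $t\mapsto\log((e^t-1)/t)$ has bounded derivatives on $[0,\infty)$, so $e^t-1$ is log-tame. Hence $\tau$, $Y^\pm$, $E^\pm$ and $d_k$ in \eqref{e.Y} and \eqref{e.bridge} are log-tame. Moreover, $y_k^\pm$ is the difference of the log-tame functions $e^tY^\pm/E^\pm\le3$ and $e^t/E^\pm\le2$, so it is tame.

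This proves the bound on $|\tilde\Sigma|_\nu$. All estimates were pointwise in $\theta$, and $w'$ was needed only for the derivatives of $v_i^\pm$. These vanish outside the windows, where $w'$ may therefore be replaced by $w$.

Finally, $f_\theta^{\tilde\Sigma}$ is obtained by composing $f_\theta^\Sigma$ with the increasing affine map that takes the $f^\Sigma_\theta$-image of the new fibre over $\theta$ onto the new fibre over $\theta+\w$. This affine map is the identity, except on arrival at the times $A_i$, $B_i$, $-N$ and $N+1$ of the tower.

On arrival at $k=A_i$ or $k=B_i$, with $1\le i\le n$, the two intervals have the same length by construction. The affine map is then a translation by $\delta_k$ times a bounded tame function. Here $\delta_k$ is log-tame, and $\delta_k\le2e^{-D_j}$ if $j\ge1$. At the two ends of the tower, the affine maps are
\[
x\mapsto u_{-N}-\frac{u_{-N}-x}{1+r_{-N}},\qquad x\mapsto s_{N+1}+(1+p_{N+1})(x-s_{N+1}).
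\]
By (P2), each of $r_{-N}$ and $p_{N+1}$ is $\chi$ times a log-tame function bounded by $e^{-H/2}\le e^{-D_j}$. This gives the estimates on $\alpha$ and $\zeta$ and completes the proof.\qed

\end{document}
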